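# Linear Smoothers Give the Narrowest Simultaneous Confidence Corridors, up to a Sharp Factor log log N

Claude

*Autonomous unpublished manuscript*

*Abstract:* Simultaneous confidence corridors for a mean image are usually centered at a linear smoother. We determine how much this restriction can cost. Consider any $N$ pixels, any Gaussian noise covariance and any symmetric convex class of mean functions. If some corridor of prescribed shape has uniform coverage over the class, then so does a linear corridor that is wider by a factor $O(\log\log N)$ at each pixel. The general bound previously available was $O(\sqrt{\log N})$. The order $\log\log N$ cannot be improved, even for independent pixel noise, and the result fails without symmetry. One convex program therefore gives the minimax width within this factor on every domain and at every resolution. As a further consequence, the minimax risk for a $p$-dimensional parameter under an arbitrary norm is characterized within a factor $O(\log p)$.

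*Key words and phrases:* Confidence bands, Functional data, Irregular domains, Linear estimation, Minimax risk, Supremum norm.

## 1. Introduction

An imaging study compares subjects at thousands of locations at once, and the effects it can establish depend on how narrow a simultaneous confidence corridor (SCC) can be made. A standard model for $n$ images on a domain $\Omega$ is
$$
Y_{ij}=\mu(z_j)+\eta_i(z_j)+\sigma(z_j)\varepsilon_{ij},\qquad i\le n,\quad j\le N, \tag{1.1}
$$
where $\mu$ is the mean image, $\eta_i$ is a subject-level random field and $\varepsilon_{ij}$ is measurement error.

Wang, Wang, Wang and Ogden (2020) constructed SCCs for (1.1) on irregular domains using penalized splines over triangulations. At sufficiently high resolution, their corridor behaves as though the images had been observed without error. Like the corridors of Degras (2011), Cao, Yang and Todem (2012) and Telschow and Schwartzman (2022), it is centered at a linear smoother. This leaves a basic question. On a complicated domain, at an arbitrary resolution and under arbitrary spatial correlation, could a different kind of procedure give a much narrower corridor?

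For one location the answer is classical. Over any convex class, affine estimators and intervals are minimax up to a constant (Ibragimov and Khasminskii, 1984; Donoho, 1994a). Combining this with a union bound shows that linear corridors lose at most a factor $O(\sqrt{\log N})$. To our knowledge, no better general bound was known. That factor is the entire cost of simultaneity, so the bound does not say whether a linear corridor pays this cost needlessly.

Sharper results require additional structure. Korostelev (1993) and Donoho (1994b) solved the sup-norm problem for Hölder classes in white noise. Berger, Hermann and Holzmann (2023) obtained sup-norm rates for functional data with Hölder means. Juditsky and Nemirovski (2018, 2020) proved near-optimality of linear and polyhedral estimates, up to logarithmic factors, for special families of convex sets and norms. For Euclidean loss, Neykov (2023) characterized the minimax rate over bounded convex sets. Under that loss, linear estimators can lose a polynomial factor (Donoho, Liu and MacGibbon, 1990).

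We show that, over all symmetric convex classes and all Gaussian covariances, the largest possible loss from using a linear corridor is of exact order $\log\log N$.

Section 2 states the results for estimation, and Section 3 transfers them to corridors. Section 4 describes the convex program, and Section 5 discusses limitations. All proofs are in the Appendix.

## 2. Models and Estimation Method

### 2.1. The Gaussian Linear Model

Write $|\cdot|$ for the Euclidean norm and $\|\cdot\|$ for the maximum norm. We study
$$
X=A\mu+\xi,\qquad \xi\sim N(0,I_D),\qquad \mu\in\mathcal F, \tag{2.1}
$$
with target $L\mu\in\mathbb R^N$, $N\ge2$. Here $\mathcal F$ is a nonempty subset of a real vector space. We assume the following.

- **(A1)** $\mathcal F$ is convex and $\mathcal F=-\mathcal F$.
- **(A2)** $A$ and $L$ are known linear maps.

Suppose the images in (1.1) are Gaussian with known nonsingular covariance matrix $\Sigma$. Their average $\bar Y$ is sufficient, and $X=\sqrt n\,\Sigma^{-1/2}\bar Y$ follows (2.1), with $L\mu=(\mu(z_j))_{j\le N}$.

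Assumption (A1) covers Hölder, Sobolev, Besov and total variation balls on any domain, as well as bounds on a spline roughness penalty. The class may be unbounded.

### 2.2. Linear Smoothers

The minimax risk is
$$
R^*=\inf_T\sup_{\mu\in\mathcal F}E\|T(X)-L\mu\|.
$$
Let $R_{\rm lin}$ be the same infimum over affine maps $T(X)=c+BX$. For a matrix $B$ with rows $b_j$, define
$$
\beta_j(b)=\sup_{\mu\in\mathcal F}|(L\mu)_j-\langle b,A\mu\rangle|,\qquad
\Gamma(B)=\max_j\beta_j(b_j)+E\|B\xi\|. \tag{2.2}
$$
The function $\Gamma$ is convex, lower semicontinuous and coercive, so it attains its minimum $\Gamma^*$.

If $c+BX$ has maximal risk $\rho$, then
$$
\max_j\beta_j(b_j)\le\rho,\qquad E\|B\xi\|\le\rho. \tag{2.3}
$$
The first bound follows by comparing the biases at $\mu$ and $-\mu$. The second follows from convexity of the norm and symmetry of $\xi$. Hence $\Gamma^*/2\le R_{\rm lin}\le\Gamma^*$.

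### 2.3. Theoretical Properties of the Estimators

Let
$$
\omega(t)=\sup\{\|L\mu\|:\mu\in\mathcal F,\ |A\mu|\le t\},\qquad \ell_N=\log_2\log(2N)+5 .
$$
The modulus $\omega$ is concave and nondecreasing.

**Theorem 2.1.** *Under (A1) and (A2),*
$$
R^*\le R_{\rm lin}\le\Gamma^*\le 3\,\ell_N\,R^* .
$$
*More precisely, if $R^*<\infty$, then for every integer $k\ge0$,*
$$
\Gamma^*\le 6kR^*+3\,\omega\big(2^{-k}\sqrt{\log(2N)}\big). \tag{2.4}
$$

The case $k=0$ of (2.4) is the classical union bound. Each further step halves the argument of the modulus, at an additive cost of $6R^*$.

The proof starts from a prior that is dual to the best linear smoother. This prior may be easy for a nonlinear estimator, because fine detail in an image can reveal its coarse structure. We therefore replace the prior repeatedly by the law of its posterior mean. Each replacement divides the signal energy by at least four, but changes the target by at most $2R^*$ on average.

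The next theorem shows that all of these steps can be needed.

**Theorem 2.2.** *There is an absolute constant $c>0$ such that, for every sufficiently large $N$, some compact symmetric convex set $\mathcal F\subset\mathbb R^N$ satisfies, with $A=L=I_N$,*
$$
R_{\rm lin}\ge c\,(\log\log N)\,R^*>0 .
$$

For one location, the classical theory does not need symmetry. For many locations, symmetry is essential.

**Proposition 2.1.** *For every sufficiently large $N$, there is a model (2.1) with $\mathcal F$ compact and convex, but not symmetric, in which*
$$
R_{\rm lin}\ge c\sqrt{\log N/\log\log N}\;R^*>0 .
$$

Theorem 2.1 also applies to other losses. Let $L\mu\in\mathbb R^p$, and let $\|\cdot\|_\circ$ be any norm on $\mathbb R^p$. Choose a $1/2$-net $a_1,\dots,a_N$ of the dual unit sphere with $N\le5^p$. Let $B$ minimize (2.2) for the targets $\langle a_j,L\mu\rangle$, and let $\hat v$ minimize $\max_j|\langle a_j,v\rangle-(BX)_j|$ over $v\in\mathbb R^p$. This is a variant of the polyhedral estimate of Juditsky and Nemirovski (2020).

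**Corollary 2.1.** *Under (A1) and (A2), the minimax risk $R^*_\circ$ for the norm $\|\cdot\|_\circ$ satisfies*
$$
R_\circ^*\le\sup_{\mu\in\mathcal F}E\|\hat v-L\mu\|_\circ\le4\Gamma^*\le C\log(2p)\,R_\circ^*,
$$
*where $C$ is an absolute constant.*

## 3. Simultaneous Confidence Corridors

### 3.1. One Sample

A corridor consists of intervals $T_j(X)\pm W_j(X)$, $j\le N$. It is *honest* if, for every $\mu\in\mathcal F$, it covers all coordinates of $L\mu$ with probability at least $1-\alpha$.

On an irregular domain the attainable width varies with location, so we allow any profile $w_1,\dots,w_N>0$. For a matrix $B$, let $q_{1-\alpha}$ be the $(1-\alpha)$-quantile of $\max_j|\langle b_j,\xi\rangle|/w_j$. The linear corridor
$$
(BX)_j\pm\{\beta_j(b_j)+q_{1-\alpha}w_j\},\qquad j\le N, \tag{3.1}
$$
is honest by the triangle inequality.

**Theorem 3.1.** *Fix $0<\alpha<1/2$. There are constants $C_\alpha,c_\alpha>0$, depending only on $\alpha$, with the following properties.*

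*(i) Assume (A1) and (A2). Suppose some honest corridor, with arbitrary center and random widths, satisfies*
$$
\sup_{\mu\in\mathcal F}E\max_jW_j/w_j\le1 .
$$
*Then there is a matrix $B$ for which (3.1) has half-width at most $C_\alpha\ell_Nw_j$ at every pixel $j$.*

*(ii) For the class in Theorem 2.2, there is an honest corridor of constant half-width $w>0$, while every honest corridor with an affine center satisfies*
$$
\sup_{\mu\in\mathcal F}E\max_jW_j\ge c_\alpha\,w\log\log N .
$$

In (1.1), it is enough to know a matrix $\Sigma_0$ with $\Sigma\preceq\Sigma_0$. The corridor computed from $\Sigma_0$ remains honest by Anderson's inequality. Any competitor that is honest for all such $\Sigma$ must be honest at $\Sigma_0$, so part (i) applies to the worst-case widths.

The target locations need not be observed pixels. Suppose each $z\in\Omega$ has a target location $z_j$ with $\sup_{\mathcal F}|\mu(z)-\mu(z_j)|\le\delta$. Widening (3.1) by $\delta$ then gives an honest corridor over all of $\Omega$.

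### 3.2. Extension to Two Samples, Regression and Repeated Visits

For two groups, take the parameter to be $(\mu_1,\mu_2)\in\mathcal F\times\mathcal F$ and the target to be $\mu_1-\mu_2$. For image-on-scalar regression, take the parameter to be the vector of coefficient images. For longitudinal images, stack the visits and whiten by their joint covariance.

With Gaussian errors, a fixed design and a known or dominating covariance, each of these is an instance of (2.1). Theorem 3.1(i) applies with $N$ equal to the number of quantities covered.

## 4. Implementation

The matrix in Theorem 3.1(i) solves the finite-dimensional convex program
$$
\min_B\ \max_j\frac{\beta_j(b_j)}{w_j}+E\max_j\frac{|\langle b_j,\xi\rangle|}{w_j}. \tag{4.1}
$$

The domain enters only through $A$, $L$ and $\mathcal F$. For example, suppose $\mathcal F$ is defined by $|\mu(z_j)-\mu(z_k)|\le d_\Omega(z_j,z_k)$, where $d_\Omega$ is distance measured inside $\Omega$. Then each $\beta_j$ is the value of a linear program. The expectation in (4.1) and the quantile in (3.1) can be approximated by simulating $\xi$.

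The program also provides a benchmark. By Theorem 2.1, no estimator has maximal weighted sup-norm risk below the value of (4.1) divided by $3\ell_N$. Evaluating the objective at a given spline or kernel smoother therefore bounds the gain available from any other method.

## 5. Discussion

Under (A1), the search for the narrowest SCC reduces to a linear problem at a cost of order $\log\log N$, and no smaller order is valid in general. No regularity of the domain, the design or the covariance is required.

The result concerns orders of magnitude. Our constants are not optimized, and at ordinary image sizes they do not improve numerically on the union bound. The theorem concerns the best linear smoother, and does not assert that a particular penalized spline attains it. It also does not address adaptation to an unknown class or covariance.

For non-Gaussian images and a fixed $B$, the coverage of (3.1) is a question of Gaussian approximation over rectangles. Bounds allowing arbitrary covariance are given by Chernozhukov, Chetverikov, Kato and Koike (2026) and by Lopes and Masini (2026).

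We do not know whether $\log\log N$ can be replaced by a constant for translation-invariant problems, or whether the factor $\log p$ in Corollary 2.1 is sharp.

## Appendix. Technical Proofs

Put $K=\{(A\mu,L\mu):\mu\in\mathcal F\}$, and write its points as $(\theta,\tau)$. The risk of an estimator depends on $\mu$ only through this pair.

### A.1. A Prior Dual to the Best Linear Smoother

The next lemma is related to the duality between sub-Gaussian laws and convex sets of large Gaussian measure in Dadush, Garg, Lovett and Nikolov (2019). We prove the form we need directly.

**Lemma A.1.** *For every $\gamma<\Gamma^*$, there is a finitely supported random point $(\theta,\tau)\in K$ such that*
$$
E\|\tau\|\ge\gamma/3,\qquad E|\theta|^2\le\log(2N),
$$
*and*
$$
Ee^{\langle b,\theta\rangle}\le e^{|b|^2/8}\quad\text{for all }b\in\mathbb R^D. \tag{A.1}
$$

*Proof.* **Reduction to a polytope.** Choose increasing symmetric polytopes $K_r\subset K$ with dense union. Define $\Gamma_r$ by (2.2) with $K_r$ in place of $K$, so that $\Gamma_r\uparrow\Gamma$ pointwise.

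If the minima of $\Gamma_r$ stay bounded, their minimizers stay bounded by coercivity. Any limit point $B$ of the minimizers satisfies $\Gamma(B)\le\lim_r\min\Gamma_r$. Thus $\min\Gamma_r\uparrow\Gamma^*$ in all cases. Fix $r$ with $\min\Gamma_r>\gamma$.

**An auxiliary objective.** Let $j$ range over $\{\pm1,\dots,\pm N\}$, with $\tau_{-j}=-\tau_j$. For $2N$ unrestricted vectors $b_j$, put
$$
h_j=\max_{(\theta,\tau)\in K_r}\{\tau_j-\langle b_j,\theta\rangle\}\ge0,\qquad
\Psi(b)=E\max_j\{h_j+\tfrac12\langle b_j,\xi\rangle\}.
$$
Then $\max_jh_j\le\Psi(b)$ and $E\max_j\langle b_j,\xi\rangle\le2\Psi(b)$.

Let $B$ have rows $(b_j-b_{-j})/2$, $1\le j\le N$. By symmetry of $K_r$, its $j$th bias is at most $(h_j+h_{-j})/2$. Also,
$$
\|B\xi\|\le\tfrac12\max_j\langle b_j,\xi\rangle+\tfrac12\max_j\langle b_j,-\xi\rangle .
$$
Hence $\Gamma_r(B)\le3\Psi(b)$, and so $\inf\Psi\ge\gamma/3$.

**Duality.** Consider all arrays $(P_j,g_j,\theta^j,\tau^j)_j$ such that
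$$
P_j=Ep_j(\xi),\qquad g_j=E\{p_j(\xi)\xi\},\qquad(\theta^j,\tau^j)\in P_jK_r,
$$
for some measurable functions $p_j\ge0$ with sum one. These arrays form a convex set $\mathcal W$. It is compact, by weak-* compactness of the set of $(p_j)$. Maximizing first over $(\theta^j,\tau^j)$ and then over $(p_j)$ gives
$$
\Psi(b)=\max_{\mathcal W}\sum_j\big\{\tau^j_j+\langle b_j,\tfrac12g_j-\theta^j\rangle\big\}.
$$

The expression is affine in each argument and $\mathcal W$ is compact and convex. The minimax theorem therefore allows us to exchange $\inf_b$ and $\max_{\mathcal W}$. The infimum over $b$ is $-\infty$ unless $\theta^j=g_j/2$ for every $j$. So some array satisfies these equalities and has $\sum_j\tau_j^j\ge\gamma/3$.

**The prior.** Draw $J$ with $P(J=j\mid\xi)=p_j(\xi)$, and set $(\theta,\tau)=(\theta^J,\tau^J)/P_J\in K_r$. Then
$$
E\|\tau\|\ge\gamma/3,\qquad\theta=\tfrac12E(\xi\mid J).
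$$
Jensen's inequality gives (A.1). For $v=E(\xi\mid J=j)$, it also gives
$$
e^{|v|^2}\le E(e^{\langle v,\xi\rangle}\mid J=j)\le e^{|v|^2/2}/P_j .
$$
Therefore $E|\theta|^2\le\frac12\sum_jP_j\log(1/P_j)\le\log(2N)$. ∎

### A.2. Proofs of Theorem 2.1 and Corollary 2.1

The next lemma combines two standard information inequalities. The first is used, for example, by Russo and Zou (2016).

**Lemma A.2.** *Let $\theta$ be bounded and satisfy (A.1). Let $X=\theta+\xi'$, with $\xi'$ standard Gaussian and independent of $\theta$. Then $m=E(\theta\mid X)$ satisfies (A.1), and $E|m|^2\le\frac14E|\theta|^2$.*

*Proof.* The first assertion is Jensen's inequality.

Let $\Pi$ be the prior and $\Pi_X$ the posterior. The variational formula for relative entropy gives
$$
\langle b,m\rangle\le{\rm KL}(\Pi_X\,\|\,\Pi)+|b|^2/8\quad\text{for all }b .
$$
Take $b=4m$ and average over $X$. This yields $2E|m|^2\le I(\theta;X)$, where $I$ is mutual information. Finally,
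$$
I(\theta;X)\le E\,{\rm KL}\{N(\theta,I_D)\,\|\,N(0,I_D)\}=\tfrac12E|\theta|^2 .\qquad∎
$$

*Proof of Theorem 2.1.* We may assume $R^*<\infty$. Testing $(\theta,\tau)\in K$ against its negative gives
$$
R^*\ge\|\tau\|\int\min(\varphi_\theta,\varphi_{-\theta})=2\Phi(-|\theta|)\,\|\tau\|,
$$
where $\varphi_\theta$ is the density of $N(\theta,I_D)$ and $\Phi$ is the standard normal distribution function. Since $\Phi(-2/3)>1/4$, we have $\omega(2/3)\le2R^*$. By scaling, $\omega$ is finite and
$$
\omega(1)\le3R^*. \tag{A.2}
$$

Take $(\theta_0,\tau_0)$ from Lemma A.1. Using fresh independent standard Gaussian vectors $\xi_k$, define
$$
X_k=\theta_k+\xi_k,\qquad(\theta_{k+1},\tau_{k+1})=E\{(\theta_k,\tau_k)\mid X_k\}.
$$
All these points lie in the convex hull of the initial support, and hence in $K$. By Lemma A.2 and induction,
$$
E|\theta_k|^2\le4^{-k}\log(2N).
$$

Let $T$ be an estimator with maximal risk $\rho$. Then $E\|T(X_k)-\tau_k\|\le\rho$. Conditional Jensen's inequality gives $E\|T(X_k)-\tau_{k+1}\|\le\rho$ as well. Taking the infimum over $T$, we obtain
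$$
E\|\tau_k-\tau_{k+1}\|\le2R^* .
$$

Since $\|\tau_k\|\le\omega(|\theta_k|)$ and $\omega$ is concave and nondecreasing,
$$
\gamma/3\le E\|\tau_0\|\le2kR^*+\omega\big(2^{-k}\sqrt{\log(2N)}\big).
$$
Letting $\gamma\uparrow\Gamma^*$ proves (2.4). With $k=\lceil\frac12\log_2\log(2N)\rceil$, (A.2) gives $\Gamma^*\le(6k+9)R^*\le3\ell_NR^*$. ∎

*Proof of Corollary 2.1.* The net satisfies
$$
\tfrac12\|v\|_\circ\le\max_j|\langle a_j,v\rangle|\le\|v\|_\circ .
$$
The left inequality and the definition of $\hat v$ give
$$
\|\hat v-L\mu\|_\circ\le4\max_j|(BX)_j-\langle a_j,L\mu\rangle| .
$$
The right inequality shows that the minimax risk for the $N$ targets is at most $R_\circ^*$. Apply Theorem 2.1, noting that $\ell_N=O(\log(2p))$. ∎

### A.3. Proof of Theorem 2.2

We construct a class in which the energy of fine details reveals the position of coarse features. This uses the familiar fact that a signal can be detected by a chi-square test when it is too weak to be estimated (Ingster and Suslina, 2003).

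**Step 1: A tree and nearly orthogonal subspaces.** Fix an integer $H\ge1$, and set
$$
Q=2^{33},\qquad m_l=Q^{H+l},\qquad q_i=4^{i+4}\qquad(1\le l,i\le H).
$$
A *leaf* is a sequence $x=(x_1,\dots,x_H)$ with $x_l\in\{-1,1\}^{m_l}$. Its prefixes $x_{\le j}$ are the *nodes* of depth $j$, and the root has depth zero. For $j\ge1$ there are at most $e^{2m_j}$ nodes of depth $j$. In particular, there are at most $e^{m_l}$ nodes of depth $l-1$.

For each $l,i$ and each node $p$ of depth $l-1$, choose an isometry $U_p^{l,i}:\mathbb R^{m_l}\to\mathbb R^{q_im_l}$ so that
$$
\big\|(U_p^{l,i})^\top U_{p'}^{l,i}\big\|_{\rm op}\le8/\sqrt{q_i}=2^{-i-1}\qquad(p\ne p'). \tag{A.3}
$$

Independent Haar-distributed isometries satisfy (A.3) with positive probability. Indeed, for fixed unit vectors $y,y'$,
$$
P\big\{|\langle U^{l,i}_py,U^{l,i}_{p'}y'\rangle|>4/\sqrt{q_i}\big\}\le2e^{-8m_l}.
$$
The operator norm is at most twice the maximum over two $1/4$-nets, each of size at most $9^{m_l}$. For each $(l,i)$, a union bound gives failure probability at most $2e^{2m_l}81^{m_l}e^{-8m_l}<1$.

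**Step 2: Signals and targets.** The parameter is a signed measure $\nu$ on the leaves with $\sum_x|\nu(x)|\le1$. For a node $u$, let $s(u)$ be the sum of $|\nu(x)|$ over the leaves below $u$. For a node $p$ of depth $l-1$, put
$$
v_p=\sum_{x:\,x_{<l}=p}\nu(x)\,x_l .
$$
Thus $|v_p|\le\sqrt{m_l}\,s(p)$. The target at a leaf is
$$
\tau(x)=\sum_{l=1}^Ht_l(x),\qquad t_l(x)=\langle v_{x_{<l}},x_l\rangle/m_l\in[-1,1].
$$

The signal $\theta$ has one block for each triple $(l,i,u)$, where $u$ has depth $\max(l-i,0)$:
$$
\theta_{l,i,u}=2^{-i}\sum_pU_p^{l,i}v_p .
$$
The sum is over the nodes $p$ of depth $l-1$ that have $u$ as a prefix. Both $\theta$ and $\tau$ are linear in $\nu$.

For $i<l$ and $u=x_{\le l-i}$,
$$
2^{-i}\sqrt{m_l}\,\{|t_l(x)|-2^{-i-1}\}\ \le\ |\theta_{l,i,u}|\ \le\ 2^{-i}\sqrt{m_l}\,s(u). \tag{A.4}
$$
The upper bound is the triangle inequality. For the lower bound, take the inner product with the unit vector $U^{l,i}_{x_{<l}}x_l/\sqrt{m_l}$, and use (A.3) together with $\sum_p|v_p|\le\sqrt{m_l}$.

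**Step 3: A nonlinear estimator with risk at most 4.** Suppose we observe $X=\theta+\xi$. For a block $(l,i,u)$ with $i<l$, put
$$
d=q_im_l,\qquad a=16^{-i}m_l/4 .
$$
This block *flags* $u$ if $|X_{l,i,u}|^2\ge d+a/2$. It *errs* if it flags $u$ when $|\theta_{l,i,u}|^2\le a/4$, or fails to flag $u$ when $|\theta_{l,i,u}|^2\ge a$.

For a noncentral chi-square variable $Z\sim\chi_d^2(\lambda)$ and $y>0$, Birgé (2001, Lemma 8.1) gives
$$
P\{Z\ge d+\lambda+2\sqrt{(d+2\lambda)y}+2y\}\le e^{-y},
$$
$$
P\{Z\le d+\lambda-2\sqrt{(d+2\lambda)y}\}\le e^{-y}.
$$
The law of $Z$ is stochastically increasing in $\lambda$, and $a\le d$. A block therefore errs with probability at most $\exp\{-a^2/(400d)\}$. With $j=l-i$,
$$
a^2/d=2^{-10i-12}m_l=2^{23i-12}m_j\ge1200\,m_j .
$$
Summing over blocks, the event $G$ that no block errs satisfies $P(G^c)\le H^2e^{-m_1}$.

Call a node *found* if it is a prefix of a flagged node, including that node itself. Let $j(x)$ be the depth of the longest found prefix of $x$, or zero if there is none. On $G$, (A.4) has two consequences.

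- Every found node has $s(u)>2^{-H-2}$. At each depth, the nodes with this property form a nonrandom set of size at most $2^{H+2}$.
- If $l\ge j(x)+2$, then $|t_l(x)|<2^{-(l-j(x)-1)}$. Otherwise the block with $i=l-j(x)-1$ would flag $x_{\le j(x)+1}$.

The second consequence gives $\sum_{l>j(x)}|t_l(x)|\le2$.

For $p=x_{<l}$, the statistic
$$
2\langle X_{l,1,p},U_p^{l,1}x_l\rangle/m_l
$$
is $N(t_l(x),4/m_l)$ and depends on $x$ only through $x_{\le l}$. Let $\hat t_l(x)$ be its truncation to $[-1,1]$, and put
$$
\hat\tau(x)=\sum_{l\le j(x)}\hat t_l(x).
$$
The error is always at most $2H$. On $G$, we apply the Gaussian maximal inequality to the nonrandom sets described above. This gives, for every $\nu$,
$$
E\|\hat\tau-\tau\|\le2+\sum_{l=1}^H2\sqrt{\frac{2\log2^{H+3}}{m_l}}+2H^3e^{-m_1}\le4 . \tag{A.5}
$$

**Step 4: A leaf selected by the noise.** Let $\theta^x$ be the signal when $\nu$ is the unit mass at $x$. Its level-$l$ part is $V_{x_{<l}}x_l$, where the matrix $V_p$ depends only on $p$ and satisfies
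$$
V_p^\top V_p=\lambda_0^2I,\qquad\lambda_0^2=\sum_{i=1}^H4^{-i}\le\tfrac13 .
$$

Let $\xi^{(l)}$ be the level-$l$ part of $\xi$. Define a random leaf recursively, taking signs coordinatewise:
$$
J_l={\rm sign}\big(V_{J_{<l}}^\top\xi^{(l)}\big).
$$
For fixed $x$, the event $\{J=x\}$ is an intersection of independent events, one for each level. Each prescribes the signs of orthonormal Gaussian coordinates. Consequently,
$$
E(\xi\mid J=x)=\kappa\,\theta^x,\qquad\kappa=\sqrt{2/\pi}\,/\lambda_0\ge1 . \tag{A.6}
$$

**Step 5: An image with independent pixel noise.** Let $N_0$ be the number of leaves and $D$ the dimension of $\theta$. Set
$$
\epsilon=(2H\sqrt{N_0})^{-1},\qquad M=\lceil m_H/\epsilon^2\rceil .
$$
Let $S\theta=M^{-1/2}(\theta,\dots,\theta)$ consist of $M$ copies of $\theta$, so that $S$ is an isometry. Define
$$
\mathcal F=\Big\{(\epsilon\tau,\,S\theta):\ \sum_x|\nu(x)|\le1\Big\}\subset\mathbb R^{N_0+MD}.
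$$
This class is compact, convex, symmetric and nonzero, so $R^*>0$.

We observe $\mu+\zeta$, where $\zeta=(\zeta',\zeta'')$ is standard Gaussian. Applying $S^\top$ to the second block gives $\theta+\xi$, with $\xi=S^\top\zeta''$. Estimate the first block by $\epsilon\hat\tau$ and the second by zero. Since $\|S\theta\|\le\sqrt{m_H/M}\le\epsilon$, (A.5) gives
$$
R^*\le5\epsilon .
$$

Now let an affine estimator have maximal risk $\rho$, and let $b_x=(b_x',b_x'')$ be its row for the leaf $x$. By (2.3), $|b_x|\le\sqrt{\pi/2}\,\rho$. Since $|\epsilon\tau|\le1/2$, it follows that $|\langle b_x',\epsilon\tau\rangle|\le\rho$.

When $\nu$ is the unit mass at $x$, we have $\tau(x)=H$. The bias bound in (2.3) then gives
$$
\langle b_x'',S\theta^x\rangle\ge\epsilon H-2\rho\quad\text{for every }x .
$$
Either $\rho\ge\epsilon H/2$, or (2.3) and (A.6) give
$$
\rho\ge E\langle b_J,\zeta\rangle=\kappa\,E\langle b''_J,S\theta^J\rangle\ge\epsilon H-2\rho .
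$$
In both cases $\rho\ge\epsilon H/3$. Thus $R_{\rm lin}/R^*\ge H/15$.

Finally, $\log(N_0+MD)\le Cm_H=CQ^{2H}$. Given a large $N$, choose the largest $H$ with $N_0+MD\le N$, and append pixels on which every mean is zero. Neither risk bound is affected, and $H\ge c\log\log N$. ∎

### A.4. Proof of Proposition 2.1

Let $r=\sqrt{\log N}$, and let $\mathcal F$ consist of the pairs $(v,h)\in\mathbb R^{2N}$ with
$$
v_j\ge0,\qquad\sum_jv_j=1,\qquad|h_j|\le rv_j .
$$
Observe $(Mv,h)+\xi$, with target $h$. Choose $M$ so large that the direct estimate $\hat v$ satisfies $P(\|\hat v-v\|>1/r)\le1/r$.

If $\hat v_j\ge2/r$, estimate $h_j$ by its observation truncated to $[-r,r]$. Otherwise estimate it by zero. When $\|\hat v-v\|\le1/r$, every omitted coordinate has $|h_j|\le3$. The retained coordinates lie in the nonrandom set $\{j:v_j\ge1/r\}$, which has at most $r$ elements. Hence
$$
R^*\le5+\sqrt{2\log(2r)} .
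$$

Suppose an affine estimator has maximal risk $\rho\le r/4$. Let $b_{jk}$ be the coefficient of the observation of $h_k$ in row $j$. Comparing the parameters $(e_k,re_k)$ and $(e_k,-re_k)$ gives $|b_{jk}-1_{\{j=k\}}|\le1/4$. The rows are therefore pairwise at distance at least $1/2$. Sudakov's minoration gives
$$
\rho\ge E\|B\xi\|\ge c\sqrt{\log N}.
$$
Thus $R_{\rm lin}\ge c'r$, as required. ∎

### A.5. Proof of Theorem 3.1

Put $\alpha'=(\alpha+1/2)/2<1/2$ and $a=1/(\alpha'-\alpha)$.

*(i)* After rescaling the targets, we may assume $w_j=1$. By honesty and Markov's inequality, the center $T$ satisfies
$$
P(\|T(X)-L\mu\|>a)\le\alpha'\quad\text{for all }\mu\in\mathcal F .
$$
We convert this into a bound on expected loss by taking medians and intersecting confidence sets. The latter device appears in Devroye, Lerasle, Lugosi and Oliveira (2016).

For each $m\ge1$, generate independent standard Gaussian vectors $\zeta_1,\dots,\zeta_m$, with average $\bar\zeta$. The vectors
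$$
X^{(i)}=X/\sqrt m+\zeta_i-\bar\zeta,\qquad i\le m,
$$
are independent $N(A\mu/\sqrt m,I_D)$, and $\mu/\sqrt m\in\mathcal F$.

Let $T_m$ be $\sqrt m$ times the coordinatewise median of the $T(X^{(i)})$. Let $\mathcal C_m$ be the cube with center $T_m$ and half-width $a\sqrt m$. By Hoeffding's inequality,
$$
P(L\mu\notin\mathcal C_m)\le\exp\{-2(1/2-\alpha')^2m\}.
$$
Let $m_0$ be the least integer such that $L\mu\in\mathcal C_m$ for every $m\ge m_0$. Its tail is exponential, with constants depending only on $\alpha$.

Take the center of the first nonempty set in the sequence $\bigcap_{m\ge k}\mathcal C_m$, $k=1,2,\dots$. This point belongs to $\mathcal C_{m_0}$, so its error is at most $2a\sqrt{m_0}$. Averaging over the auxiliary randomness gives a nonrandomized estimator with no larger risk. Hence $R^*\le C_\alpha$.

By Theorem 2.1, a minimizer $B$ of $\Gamma$ has $\Gamma(B)\le3C_\alpha\ell_N$. We have $\beta_j(b_j)\le\Gamma(B)$, and Markov's inequality gives $q_{1-\alpha}\le\Gamma(B)/\alpha$. This proves (i).

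*(ii)* An estimator with maximal risk at most $2R^*$ gives an honest corridor of half-width $w=2R^*/\alpha$.

Suppose an honest corridor has center $c+BX$, and put $W=\sup_\mu E\max_jW_j$. Its error is $e_\mu+B\xi$, with $e_\mu$ deterministic. Each of the two events
$$
\{\|e_\mu+B\xi\|\le aW\},\qquad\{\|e_\mu-B\xi\|\le aW\}
$$
has probability at least $1-\alpha'$. Their intersection has probability at least $1-2\alpha'>0$. Therefore
$$
\|e_\mu\|\le aW,\qquad P(\|B\xi\|\le aW)\ge1-2\alpha' .
$$

The second bound implies $\max_j|b_j|\le C_\alpha W$. Gaussian concentration then gives $E\|B\xi\|\le C_\alpha W$, after enlarging the constant. Hence $R_{\rm lin}\le C_\alpha W$, and Theorem 2.2 completes the proof. ∎

## References

Berger, M., Hermann, P. and Holzmann, H. (2023). From dense to sparse design: Optimal rates under the supremum norm for estimating the mean function in functional data analysis. arXiv:2306.04550.

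Birgé, L. (2001). An alternative point of view on Lepski's method. In *State of the Art in Probability and Statistics*, IMS, 113–133.

Cao, G., Yang, L. and Todem, D. (2012). Simultaneous inference for the mean function based on dense functional data. *J. Nonparametr. Stat.* 24, 359–377.

Chernozhukov, V., Chetverikov, D., Kato, K. and Koike, Y. (2026). Sharp high-dimensional Gaussian approximations over rectangles without covariance restrictions. arXiv:2611.21474.

Dadush, D., Garg, S., Lovett, S. and Nikolov, A. (2019). Towards a constructive version of Banaszczyk's vector balancing theorem. *Theory Comput.* 15.

Degras, D. (2011). Simultaneous confidence bands for nonparametric regression with functional data. *Statist. Sinica* 21, 1735–1765.

Devroye, L., Lerasle, M., Lugosi, G. and Oliveira, R. I. (2016). Sub-Gaussian mean estimators. *Ann. Statist.* 44, 2695–2725.

Donoho, D. L. (1994a). Statistical estimation and optimal recovery. *Ann. Statist.* 22, 238–270.

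Donoho, D. L. (1994b). Asymptotic minimax risk for sup-norm loss: Solution via optimal recovery. *Probab. Theory Related Fields* 99, 145–170.

Donoho, D. L., Liu, R. C. and MacGibbon, B. (1990). Minimax risk over hyperrectangles, and implications. *Ann. Statist.* 18, 1416–1437.

Ibragimov, I. A. and Khasminskii, R. Z. (1984). On nonparametric estimation of the value of a linear functional in Gaussian white noise. *Theory Probab. Appl.* 29, 18–32.

Ingster, Y. I. and Suslina, I. A. (2003). *Nonparametric Goodness-of-Fit Testing Under Gaussian Models.* Springer.

Juditsky, A. and Nemirovski, A. (2018). Near-optimality of linear recovery from indirect observations. *Math. Stat. Learn.* 1, 171–225.

Juditsky, A. and Nemirovski, A. (2020). On polyhedral estimation of signals via indirect observations. *Electron. J. Stat.* 14, 458–502.

Lopes, M. E. and Masini, R. (2026). High-dimensional Gaussian and bootstrap approximation: Near $1/\sqrt n$ rates with general covariance. arXiv:2611.17923.

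Neykov, M. (2023). On the minimax rate of the Gaussian sequence model under bounded convex constraints. *IEEE Trans. Inform. Theory* 69, 1244–1260.

Telschow, F. J. E. and Schwartzman, A. (2022). Simultaneous confidence bands for functional data using the Gaussian kinematic formula. *J. Statist. Plann. Inference* 216, 70–94.

Wang, Y., Wang, G., Wang, L. and Ogden, R. T. (2020). Simultaneous confidence corridors for mean functions in functional data analysis of imaging data. *Biometrics* 76, 427–437. arXiv:2106.02718.
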